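\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thma}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newtheorem*{defin}{Definition}
\numberwithin{equation}{section}

\def\M{\mathcal{M}}
\def\cM{\overline{\mathcal{M}}}
\def\Mo{\mathcal{M}_g^{\circ}}
\def\C{\mathcal{C}}
\def\U{\mathcal{U}}
\def\Pic{\mathrm{Pic}}
\def\MP{\overline{\mathcal{MP}}_{16}}

\begin{document}

\title{On the slope of the moduli space of curves of genus 15.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Slope Conjecture of Harris and Morrison predicts that every effective divisor on $\cM_g$ has slope at least $6+12/(g+1)$. We disprove it in genus $15$, where the predicted bound is $27/4$, by showing that $\cM_{15}$ carries an effective divisor of slope less than $209/31$. This follows from a recursion comparing slopes in consecutive genera, applied to a divisor in genus $16$ whose class was computed by G.~Farkas. To prove the recursion we restrict a divisor to the locus of irreducible nodal curves, pass twice to a branch divisor, and use the integrality of divisor classes. The recursion also gives lower bounds: the slopes of $\cM_{17}$ and $\cM_{18}$ are at least $63/10$ and $61/10$.
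\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns effective divisors on the moduli space $\cM_g$ of stable complex curves. Let $D$ be the closure of a non-zero effective divisor on $\M_g$ and write
\begin{equation}
  [D]=a\lambda-b_0\delta_0-b_1\delta_1-\dots-b_{[g/2]}\delta_{[g/2]}.
  \label{eq:class}
\end{equation}
The slope of $D$ is $s(D)=a/\min_i b_i$, and $s_g$ denotes the infimum of all such slopes. We also write $s^0_g$ for the infimum of $a/b_0$ over the divisors with $b_0>0$, so that $s_g\geq s_g^0$.

J.~Harris and I.~Morrison~\cite{HMo} conjectured that $s_g\geq 6+12/(g+1)$. This is true for $g\leq 9$ and $g=11$, see~\cite{HMo,Tan}. G.~Farkas and M.~Popa~\cite{FP} found the first counterexample, in genus $10$. Counterexamples are now also known in genera $12$, $13$, $16$ and $19,\dots,23$, and in infinitely many larger genera~\cite{F06,F09,FV14,FJP1,FJP2,F26}. The behavior for large $g$ is studied in~\cite{BG}. For genus $15$ a lower bound is discussed in~\cite{Ts}, but to our knowledge no divisor of slope less than the conjectured value $27/4$ appears in the literature.

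We will need two recent results in genus $16$. Let $\MP$ be the closure of the Mukai--Petri divisor. It parametrizes curves $C$ with a semistable rank two bundle $E$ such that $\det E=\omega_C$, $h^0(E)\geq 9$ and the map $\mathrm{Sym}^2H^0(E)\to H^0(\mathrm{Sym}^2E)$ is not an isomorphism.

\begin{thma}\label{thm:input}
\textup{(i) (Farkas \cite[Theorem~5]{F26})} $\MP$ is the closure of an effective divisor on $\M_{16}$, and its class has $a=550$ and $b_0=84$.

\textup{(ii) (Farkas--Verra \cite[Theorem~1 and its proof]{FV26})} The canonical class of the coarse moduli space of stable curves of genus $16$ is not pseudo-effective.
\end{thma}

We transfer this information to other genera under the following arithmetic condition. Throughout the paper $d=2g-2$.

\begin{defin}
A triple of integers $(l,m,w)$ with $l,w\geq 1$ and $m\geq 0$ is \emph{$g$-admissible} if the polynomial
\begin{equation}
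  Q(b):=(2dw-12l+m)\,b(b+1)-(w-2)\,d\,b+d
  \label{eq:Q}
\end{equation}
is positive at every integer $b$.
\end{defin}

Our recursion (Proposition~\ref{prop:recursion}) states that for $g\geq4$ and a $g$-admissible triple
\begin{equation}
  s_g^0\geq \frac ml\quad\Longrightarrow\quad s_{g+1}^0\geq\frac{m-2w}{l}.
  \label{eq:recursion}
\end{equation}
It leads to the main theorem.

\begin{thma}\label{thm:main}
\textup{(a)} There is an effective divisor $D$ on $\cM_{15}$ with
\[
  s(D)<\frac{209}{31}<\frac{27}{4}.
\]
Thus the Slope Conjecture is false in genus $15$.

\textup{(b)} For $16\leq g\leq 48$ we have $s_g\geq (97-2g)/10$. In particular, $s_{17}\geq 63/10$ and $s_{18}\geq 61/10$.

\textup{(c)} For every $g\geq 4$ we have
\[
  12-s^0_{g+1}\leq \frac{3g-1}{3g-3}\,\bigl(12-s_g^0\bigr).
\]
\end{thma}

\begin{proof}
(a) The triple $(31,209,3)$ is $15$-admissible by Lemma~\ref{lemma:triples}(1). If $s_{15}^0\geq 209/31$, then~\eqref{eq:recursion} gives $s^0_{16}\geq 203/31$. This contradicts Theorem~\ref{thm:input}(i), because
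\[
  31\cdot 550-203\cdot 84=-2.
\]
Hence some divisor~\eqref{eq:class} on $\cM_{15}$ has $b_0>0$ and $a/b_0<209/31$. Its slope equals $a/b_0$ by Lemma~\ref{lemma:FP}.

(b) Corollary~\ref{cor:16} gives $s_{16}^0\geq 130/20$. For $0\leq j\leq 31$ the triple $(20,130-4j,2)$ is $(16+j)$-admissible by Lemma~\ref{lemma:triples}(2), since $110+4j\leq 120+8j$. Induction using~\eqref{eq:recursion} gives $s^0_{16+j}\geq (130-4j)/20$ for $0\le j\leq 32$.

(c) Take integers $l\geq1$, $m\geq0$ with $m/l\leq s_g^0$. Then $k=12l-m$ is positive, as $s_g^0<12$. After multiplying $l$ and $m$ by $6g-6$ we may assume that $w=k/(3g-3)$ is an integer and $w\geq2$. By Lemma~\ref{lemma:triples}(3) and~\eqref{eq:recursion},
\[
  12-s_{g+1}^0\leq\frac{k+2w}{l}=\frac{3g-1}{3g-3}\Bigl(12-\frac ml\Bigr).
\]
Now let $m/l$ tend to $s_g^0$.
\end{proof}

The bound in (b) exceeds Pandharipande's bound $60/(g+4)$ from~\cite{Pa} for $16\leq g\leq 41$. Parts (a) and (b) rely on the preprints~\cite{F26} and~\cite{FV26} respectively, while the recursion and part (c) use neither. We do not determine $s_{15}$ or the class of the divisor in (a). Our bounds also do not decide the Kodaira dimension in genus $17$ or $18$.

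We now outline the proof of~\eqref{eq:recursion}. Its hypothesis says that the linear functional $\ell$ with $\ell(\lambda)=l$ and $\ell(\delta_0)=m$ is non-negative on effective divisors in genus $g$. We extend $\ell$ to curves with one and two marked points by assigning the value $w$ to each relative dualizing sheaf and the value $0$ to the diagonal. The main step is to show that these extensions remain non-negative on effective divisors. Gluing the two points then gives the conclusion in genus $g+1$.

For the main step, let $D$ be a prime divisor of relative degree $n>0$ in a family of curves $p$. By adjunction, the class
\[
  R_D=p_*\bigl(D\cdot(D+\omega_p)\bigr)
\]
is effective on the base, so $\ell(R_D)\geq0$. For an admissible triple this implies $\ell(D)>-1$. Since $\ell$ is integer-valued on the Picard group, we obtain $\ell(D)\geq0$.

The closest earlier argument is that of Farkas and Popa~\cite[Section~2]{FP}. They restrict a divisor to a one-pointed moduli space in the boundary, intersect it with the Weierstrass divisor and push the result forward. We instead treat each prime component separately, through its own branch divisor, and this is what makes integrality useful. Computing a branch divisor by adjunction is classical; it is done in this form for families of spin curves in~\cite[Section~3]{Ba}.

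\bigskip
Section~\ref{sec:moduli} collects the facts about Picard groups and slopes that we use. In Section~\ref{sec:branch} we compute the classes $R_D$. The recursion is proved in Section~\ref{sec:functionals}. In Section~\ref{sec:tests} we compare our formulas with known results.

\section{Moduli space of stable curves}\label{sec:moduli}

From now on $g\geq4$. We regard $\cM_{g,n}$ as a smooth stack, and all Picard groups have integer coefficients. By~\cite{AC}, the group $\Pic(\cM_{g,n})$ is freely generated by $\lambda$, the classes $\psi_1,\dots,\psi_n$ and the classes of the boundary divisors.

\subsection{Picard groups of three open subsets.}

Let $\Mo\subset\cM_g$ be the locus of irreducible curves with at most one node and no non-trivial automorphisms. It is a smooth variety. Its complement is the union of $\Delta_1,\dots,\Delta_{[g/2]}$ and a subset of codimension at least $2$.

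Let $\pi:\C\to\Mo$ be the universal curve and put $\omega=c_1(\omega_\pi)$. Mumford's formula gives
\begin{equation}
  \kappa:=\pi_*(\omega^2)=12\lambda-\delta_0 .
  \label{eq:kappa}
\end{equation}
Let $\C'\subset\C$ be the complement of the nodes of the fibers. The nodes form a subset of codimension $2$, so we identify divisors on $\C'$ with divisors on $\C$. Finally, consider the family
\[
  p:\U=\C'\times_{\Mo}\C\longrightarrow\C'.
\]
Denote its diagonal section by $\Sigma$, and the pullbacks of $\omega$ from the two factors by $\omega_1$ and $\omega_2$. Thus $\omega_2=c_1(\omega_p)$. Pullbacks of $\lambda$, $\delta_0$ and $\kappa$ keep their names.

The varieties $\C$ and $\U$ are open in $\cM_{g,1}$ and $\cM_{g,2}$, so they are smooth. All fibers of $\pi$ and $p$ are integral nodal curves.

\begin{lemma}\label{lemma:Pic}
The following groups are free with the indicated bases:
\begin{align*}
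  \Pic(\Mo)&=\mathbb Z\lambda\oplus\mathbb Z\delta_0,\\
  \Pic(\C)&=\pi^*\Pic(\Mo)\oplus\mathbb Z\omega,\\
  \Pic(\U)&=p^*\Pic(\C')\oplus\mathbb Z\omega_2\oplus\mathbb Z\Sigma.
\end{align*}
The pullback maps $\pi^*$ and $p^*$ are injective.
\end{lemma}

\begin{proof}
The forgetful maps are flat, so in each case every divisorial component of the complement in $\cM_{g,n}$ is a boundary divisor. Passing to the open subset therefore just deletes these divisors from the basis of~\cite{AC}. The only boundary class that remains on $\Mo$ and $\C$ is $\delta_0$, and $\psi_1=\omega$ on $\C$. On $\U$ there remains also the class $\Sigma$ of the divisor where the two points lie on a rational tail. There we have $\psi_i=\omega_i+\Sigma$, so $\psi_1,\psi_2$ may be replaced by $\omega_1,\omega_2$ in the basis.
\end{proof}

\subsection{The gluing map.}

Identifying the two marked points defines a morphism $\xi:\U\to\cM_{g+1}$ whose image is dense in $\Delta_0$. The standard pullback formulas~\cite[Chapter~XVII]{ACG} restrict on $\U$ to
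\[
  \xi^*\lambda=\lambda,\qquad \xi^*\delta_0=\delta_0-\psi_1-\psi_2,\qquad \xi^*\delta_1=\Sigma,\qquad \xi^*\delta_i=0\quad(i\geq2).
\]
For a divisor $D$ on $\cM_{g+1}$ of class $a\lambda-\sum b_i\delta_i$ we get
\begin{equation}
  \xi^*[D]=a\lambda-b_0\delta_0+b_0(\omega_1+\omega_2)+(2b_0-b_1)\Sigma.
  \label{eq:gluing}
\end{equation}
This class is effective if $D$ is effective and does not contain $\Delta_0$.

\subsection{Slopes and boundary coefficients.}

For every divisor~\eqref{eq:class} we have $a\geq0$, since a complete curve in $\M_g$ passes through a general point. The Brill--Noether and Petri divisors show that $s_g^0<12$. Both facts are recalled in~\cite[Section~2]{FP}.

\begin{lemma}\label{lemma:FP}
Let $g\leq19$, and suppose that a divisor~\eqref{eq:class} satisfies $b_0>0$ and $a/b_0\leq27/4$. Then $b_i\geq 2b_0$ for all $i\geq1$. In particular, $s(D)=a/b_0$.
\end{lemma}

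\begin{proof}
By~\cite[Theorem~1.1]{FP} we have $b_1\geq12b_0-a$ and
\[
  b_i\geq(6i+18)b_0-(i+1)a\qquad (2\leq i\leq 9).
\]
Hence $b_1\geq\frac{21}{4}b_0$, and $b_i\geq\frac{45-3i}{4}b_0\geq\frac92b_0$ for $2\leq i\leq[g/2]$.
\end{proof}

\begin{cor}\label{cor:16}
We have $s^0_{16}\geq13/2$.
\end{cor}

\begin{proof}
The canonical class of the coarse space is $K=13\lambda-2\delta_0-3\delta_1-2\sum_{i\geq2}\delta_i$, see~\cite{HMu}. Suppose that a divisor $D$ has $b_0>0$ and $a/b_0<13/2$. By Lemma~\ref{lemma:FP}, the class $K-\frac{2}{b_0}[D]$ is a non-negative combination of $\lambda$ and the boundary classes. Then $K$ is pseudo-effective, contrary to Theorem~\ref{thm:input}(ii).
\end{proof}

\section{Branch divisors of multisections.}\label{sec:branch}

In this section $f:Y\to T$ stands for either of the families $\pi:\C\to\Mo$ and $p:\U\to\C'$. Let $D\subset Y$ be a prime divisor. If $D$ does not dominate $T$, then it is the pullback of a prime divisor on $T$, because $f$ is flat with integral fibers. If $D$ dominates $T$, we define
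\[
  R_D:=f_*\bigl([D]\cdot([D]+c_1(\omega_f))\bigr)\in\Pic(T).
\]

\subsection{Effectivity of $R_D$.}

The divisor $D$ may be singular, so we argue with the trace map.

\begin{lemma}\label{lemma:effective}
The class $R_D$ is represented by an effective divisor, possibly zero.
\end{lemma}

\begin{proof}
Let $Z\subset T$ be the closed set over which $D$ contains the whole fiber. Then $f^{-1}(Z)$ is a proper closed subset of $D$, so $Z$ has codimension at least $2$. We may remove it. Now $D\to T$ is finite, and it is flat because $D$ is Cohen--Macaulay and $T$ is smooth.

By adjunction, $\omega_{D/T}=\omega_f(D)|_D$. Under the identification
\[
  f_*\omega_{D/T}=\mathcal Hom(f_*\mathcal O_D,\mathcal O_T)
\]
the trace map is a global section of this line bundle. The section is non-zero, since the trace of $1$ is the degree of $D\to T$. As $D$ is integral, its zero scheme is an effective Cartier divisor on $D$. The pushforward of this divisor to $T$ is effective and has class $R_D$.
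\end{proof}

\subsection{The class of $R_D$.}

By Lemma~\ref{lemma:Pic} we can write uniquely
\begin{equation}
  [D]=b\,c_1(\omega_f)-e\Sigma+f^*\Theta,\qquad b,e\in\mathbb Z,\quad\Theta\in\Pic(T).
  \label{eq:decomposition}
\end{equation}
For $f=\pi$ we set $e=0$, and all terms with a factor $e$ are omitted. The degree of $D$ on a fiber is $n=db-e$.

\begin{lemma}\label{lemma:class}
We have
\begin{equation}
  R_D=b(b+1)\,\kappa-e(2b+1+e)\,\omega+(2n+d)\,\Theta.
  \label{eq:RD}
\end{equation}
\end{lemma}

\begin{proof}
In both families $f_*(c_1(\omega_f)^2)=\kappa$. For $f=p$ the section $\Sigma$ lies in the smooth locus of $p$, so
\[
  p_*(\omega_2\cdot\Sigma)=\omega,\qquad p_*(\Sigma^2)=-\omega.
\]
Hence the product $\bigl(b\,c_1(\omega_f)-e\Sigma\bigr)\cdot\bigl((b+1)c_1(\omega_f)-e\Sigma\bigr)$ pushes forward to the first two terms of~\eqref{eq:RD}. Its factors have degrees $n$ and $n+d$ on a fiber, so the terms linear in $f^*\Theta$ contribute $(2n+d)\Theta$. The square of $f^*\Theta$ pushes forward to zero.
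\end{proof}

\section{Lifting of test functionals.}\label{sec:functionals}

Here we prove the implication~\eqref{eq:recursion} and list the triples used in Theorem~\ref{thm:main}.

\begin{prop}\label{prop:recursion}
Let $g\geq4$ and let $(l,m,w)$ be $g$-admissible. If $s_g^0\geq m/l$, then $s_{g+1}^0\geq(m-2w)/l$.
\end{prop}

\subsection{The functional $\ell$.}

By Lemma~\ref{lemma:Pic}, the assignments
\[
  \ell(\lambda)=l,\qquad\ell(\delta_0)=m,\qquad\ell(\omega)=\ell(\omega_1)=\ell(\omega_2)=w,\qquad\ell(\Sigma)=0
\]
define homomorphisms from $\Pic(\Mo)$, $\Pic(\C)$ and $\Pic(\U)$ to $\mathbb Z$. They are compatible with $\pi^*$ and $p^*$, and we denote all three by $\ell$. By~\eqref{eq:kappa} we have $\ell(\kappa)=k:=12l-m$.

\begin{lemma}\label{lemma:identity}
Let $D\subset Y$ be a prime divisor dominating $T$, written as in~\eqref{eq:decomposition}. Then
\begin{equation}
  (2n+d)\bigl(\ell(D)+1\bigr)=\ell(R_D)+Q(b)+e(we+w-2).
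  \label{eq:identity}
\end{equation}
\end{lemma}

We first deduce the proposition and then verify this identity.

\begin{cor}\label{cor:lifting}
Let $(l,m,w)$ be $g$-admissible. If $\ell$ is non-negative on effective divisors on $T$, then it is non-negative on effective divisors on $Y$.
\end{cor}

\begin{proof}
It suffices to consider a prime divisor $D$. The claim is clear if $D$ is pulled back from $T$, so assume that $D$ dominates $T$. Then $n\geq1$.

Consider the three terms on the right of~\eqref{eq:identity}. The first is non-negative by Lemma~\ref{lemma:effective}, and the second is positive by admissibility. The third equals
\[
  (w-1)\,e(e+1)+e(e-1),
\]
which is non-negative because $e$ is an integer and $w\geq1$. Hence $\ell(D)>-1$. Since $\ell(D)$ is an integer, $\ell(D)\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:recursion}]
We first check that $\ell$ is non-negative on prime divisors of $\Mo$. For $\Delta_0$ this is the condition $m\geq0$. Any other prime divisor has class $a\lambda-b_0\delta_0$ with $a\geq0$. The inequality $la-mb_0\geq0$ is clear if $b_0\leq0$, and it follows from $s_g^0\geq m/l$ if $b_0>0$.

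Apply Corollary~\ref{cor:lifting} to $\pi$ and then to $p$. We find that $\ell$ is non-negative on effective divisors on $\U$.

Now let $D$ be the closure of an effective divisor on $\M_{g+1}$, of class $a\lambda-\sum b_i\delta_i$ with $b_0>0$. The class~\eqref{eq:gluing} is effective, so
\[
  0\leq\ell(\xi^*[D])=la-(m-2w)\,b_0.
\]
Thus $a/b_0\geq(m-2w)/l$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:identity}]
We have $\ell(\Theta)=\ell(D)-bw$. Applying $\ell$ to~\eqref{eq:RD} gives
\[
  (2n+d)\,\ell(D)=\ell(R_D)-b(b+1)k+e(2b+1+e)w+(2n+d)bw.
\]
Since $2n+d=(2b+1)d-2e$, the last term equals $2dw\,b(b+1)-dwb-2ebw$. Therefore
\[
  (2n+d)\,\ell(D)=\ell(R_D)+(2dw-k)\,b(b+1)-dwb+we(e+1).
\]
Adding $2n+d=2db+d-2e$ to both sides gives~\eqref{eq:identity}.
\end{proof}

\subsection{Admissible triples.}

\begin{lemma}\label{lemma:triples}
Let $l\geq1$ and $m\geq0$ be integers.
\begin{enumerate}
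  \item The triple $(31,209,3)$ is $15$-admissible.
  \item If $12l-m\leq8g-8$, then $(l,m,2)$ is $g$-admissible.
  \item If $12l-m=(3g-3)w$ for an integer $w\geq2$, then $(l,m,w)$ is $g$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $d=28$ and $2dw-12l+m=168-372+209=5$. So $Q(b)=5b^2-23b+28$, and the discriminant of this polynomial is $529-560<0$.

(2) We have $Q(b)=(4d-12l+m)\,b(b+1)+d\geq d$ for every integer $b$.

(3) Here $2dw-12l+m=dw/2$. Since $b(b-1)\geq0$ for integers $b$,
\[
  Q(b)=d\Bigl(\frac w2\,b(b-1)+2b+1\Bigr)\geq d\,(b^2+b+1)>0.\qedhere
\]
\end{proof}

\begin{rem}
The proof shows where the divisor of Theorem~\ref{thm:main}(a) comes from. For the triple $(31,209,3)$ we have $\ell(\xi^*\MP)=-2$. So $\xi^*\MP$ has a prime component $D_2\subset\U$ with $\ell(D_2)<0$. Either $D_2$ is pulled back from $\C'$, or $\ell(R_{D_2})<0$ by~\eqref{eq:identity}. In both cases we get a prime divisor $D_1\subset\C$ with $\ell(D_1)<0$. The required divisor is then the closure of the image of $D_1$, or of a component of its branch divisor.
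\end{rem}

\begin{rem}
Admissibility forces $w\geq k/(4g-4)$. On a fibered surface with $\omega^2=k$ and fiber class $F$, equality corresponds to $(\omega-wF)^2=0$. This threshold is familiar from the theory of heights on curves, see~\cite{Zh}. Integrality lets us come close to it. Theorem~\ref{thm:main}(c) uses the larger value $w=k/(3g-3)$ and is not strong enough to give part (a).
\end{rem}

\section{Tests for Lemma~\ref{lemma:class} and Proposition~\ref{prop:recursion}}\label{sec:tests}

We close with three checks, none of which is used above.

\subsection{Weierstrass points.}

The Weierstrass divisor in $\C$ has class $\binom{g+1}{2}\omega-\lambda$. By~\eqref{eq:RD}, the coefficient of $\lambda$ in its branch class is
\[
  3g^4+4g^3+9g^2+6g+2.
\]
Over $\M_g$ the branch locus consists of the two divisors of curves with an exceptional Weierstrass point. According to Diaz~\cite{Di} and Cukierman~\cite{Cu}, their coefficients of $\lambda$ are
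\[
  \tfrac12\,g^2(g-1)(3g-1)\qquad\text{and}\qquad\tfrac12\,(g+1)(g+2)(3g^2+3g+2).
\]
Their sum is the polynomial above.

\subsection{Bitangents.}

The terms of~\eqref{eq:RD} involving $e$ can be tested on a single curve, since the same computation applies to $C\times C\to C$. Let $C$ be a general plane quartic. Let $D$ consist of the pairs $(x,y)$ such that $y$ lies in the residual intersection of $C$ with the tangent line at $x$. Then $[D]=3\omega_1+\omega_2-2\Sigma$, so $b=1$, $e=2$, $n=2$ and $d=4$. The formula gives $R_D=(24-10)\,\omega$, of degree $56$. This is the number of points of contact of the $28$ bitangents.

\subsection{Known slopes.}

We have $s_9^0=36/5$ and $s_{11}^0=7$, because Lefschetz pencils on K3 surfaces cover the moduli space in these genera~\cite[Section~2]{FP} and the Brill--Noether divisors attain the resulting bounds. The triples $(10,72,2)$ and $(16,112,2)$ are $9$-admissible and $11$-admissible respectively. Proposition~\ref{prop:recursion} gives
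\[
  s_{10}\geq\frac{34}{5},\qquad s_{12}\geq\frac{27}{4}.
\]
These bounds agree with the equality $s_{10}=7$ of~\cite{FP} and the upper bound $s_{12}\leq4415/642$ of~\cite{FV14}.

\end{document}
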